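\documentclass[12pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{open}{Open Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\Le}{\mathcal L^n}
\newcommand{\jet}{\mathbf D}
\newcommand{\Fb}{\overline{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Truncation and lower semicontinuity]{Truncation and lower semicontinuity for functions of bounded $\A$-variation}
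\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $k$-quasiconvex integrals $\int f(x,u,\dots,D^ku)$ of linear growth are lower semicontinuous under convergence in $W^{k-1,1}$, assuming only local continuity and local coercivity. This answers a question left open by Fonseca, Leoni, Mal\'y and Paroni in 2002. We also extend the Fonseca--M\"uller relaxation formula for coercive integrands depending on $u$ to functions of bounded deformation, and to every first-order complex-elliptic operator $\A$. Both results follow from a truncation theorem, valid for complex-elliptic operators of any order, which removes the large values of a map at an arbitrarily small cost in $\A$-variation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A classical theorem of \textsc{Meyers} \cite{Meyers} says that, under natural growth and continuity conditions, the integral
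\begin{equation}\label{eq:meyers}
\int_\Omega f(x,u,Du,\dots,D^ku)\,dx
\end{equation}
is weakly lower semicontinuous in $W^{k,p}$ exactly when $f$ is $k$-quasiconvex in its last argument. For $p=1$ this does not suffice for the direct method. A sequence of bounded energy converges in general only in $W^{k-1,1}$, and its derivatives of order $k$ may concentrate.

For $k=1$, \textsc{Fonseca \& M\"uller} \cite{FM92,FM93} proved lower semicontinuity in this topology and computed the relaxation in $BV$; see also \cite{FL,RS}. Their blow-up argument produces maps $u(x_0)+r_jw_j$ with $r_j\to0$. The variable $u$ in the integrand can be frozen only where $|w_j|\ll1/r_j$, and a fixed part of the mass of $Dw_j$ may lie elsewhere. They remove this part by composing $w_j$ with a Lipschitz map that cuts off large values. No such composition is available for other operators. A truncated gradient is no longer a gradient, and the symmetric gradient of a composition involves the full gradient, which is not controlled in $L^1$ by \textsc{Ornstein}'s non-inequality \cite{Orn}.

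For $k\ge2$, \textsc{Amar \& De Cicco} \cite{AD} treated integrands that depend only on $D^ku$. \textsc{Fonseca, Leoni, Mal\'y \& Paroni} \cite{FLMP} allowed dependence on the lower derivatives when $f$ is convex, $k$-polyconvex or $1$-quasiconvex. The last condition tests $f$ with gradients of tensor fields that need not be derivatives themselves, so that composition can still be used. They left open the natural case of a $k$-quasiconvex integrand. The reduction of $2$-quasiconvexity to quasiconvexity in \cite{DFLM} requires superlinear growth.

The same difficulty appears in the space $BD$ of functions of bounded deformation. Integrands that do not depend on $u$ are well understood, both in $BD$ \cite{BFT,Rin} and for more general operators \cite{ADR,BDG}. \textsc{Caroccia, Focardi \& Van Goethem} \cite{CFV} proved an integral representation theorem in $BD$ that allows dependence on $u$. Its densities are given by asymptotic minimum problems in which $u$ is not frozen. To our knowledge it has remained unknown whether the bulk density equals $f$ when $f$ is symmetric quasiconvex.

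The purpose of this work is to solve both problems. Let $n\ge2$, let $\Omega\subset\R^n$ be open and bounded, and let
\[
\A u=\sum_{|\alpha|=k}A_\alpha\partial^\alpha u,\qquad \mathbb A(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha,
\]
where the $A_\alpha$ are linear maps between Euclidean spaces $V$ and $W$. We may and do assume that the cone $\mathcal I=\bigcup_{\xi\in\R^n}\im\mathbb A(\xi)$ spans $W$.

\begin{definition}
The operator $\A$ is \emph{complex-elliptic} if $\mathbb A(\xi)$ is injective on $\mathbb C\otimes V$ for all $\xi\in\mathbb C^n\setminus\{0\}$. The spaces $W^{\A,1}(\Omega)$ and $BV^\A(\Omega)$ consist of the maps $u\in W^{k-1,1}(\Omega;V)$ for which $\A u$ is, respectively, an integrable function or a finite measure.
\end{definition}

\begin{definition}
A continuous function $g:W\to\R$ is \emph{$\A$-quasiconvex} if $g(z)\le\fint_{B_1}g(z+\A\varphi)$ for all $z\in W$ and $\varphi\in C_c^\infty(B_1;V)$. For $\A=D^k$ this is $k$-quasiconvexity.
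\end{definition}

Our starting point is the work of \textsc{Arroyo-Rabasa \& Skorobogatova} \cite{AS}. Developing an idea of \textsc{Kohn} \cite{Kohn}, they showed that complex-ellipticity can take the place of the coarea formula: the values of $u$ near a point are controlled by the $(n-1)$-dimensional density and the Riesz potential of $|\A u|$ at that point. They also reduced operators of order $k$ to first-order ones. The full Riesz potential is too large for our purpose, since it is infinite along a flat jump. We keep only its part inside a cone. We show that this conical potential is bounded on most of the mass of $\A u$ wherever the direction of $\A u$ is almost constant. A pigeonhole argument then finds a truncation level at which the direction is almost constant.

\section{Main results}

This section contains the statements. Throughout the paper $\A$ is complex-elliptic, except in Example~\ref{ex:sharp}. We write $\jet u=(u,Du,\dots,D^{k-1}u)$, we let $Y$ be the space in which $\jet u$ takes values, and we denote by $\A^au$ the density of $\A u$ with respect to Lebesgue measure.

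\subsection{Lower semicontinuity}
Let $f:\Omega\times Y\times W\to[0,\infty)$ be a Borel function. We ask the following at every $(x_0,y_0)\in\Omega\times Y$, with constants that may depend on the point.
\begin{enumerate}[label=(H\arabic*)]
\item $f(x_0,y_0,\cdot)$ is $\A$-quasiconvex and grows at most linearly.
\item For every $\eps>0$ there is a neighbourhood of $(x_0,y_0)$ on which
\[
f(x,y,z)\ge f(x_0,y_0,z)-\eps(1+|z|)\qquad\text{for all }z\in W.
\]
\end{enumerate}

\begin{theorem}[Meyers' theorem in $W^{k,1}$]\label{thm:meyers}
Let $\A=D^k$ and assume \textup{(H1)} and \textup{(H2)}. Assume also that, for every $(x_0,y_0)$, either $f(x_0,y_0,\cdot)\equiv0$ or $f(x_0,y_0,z)\ge c|z|-C$ for some $c,C>0$. If $u_j\in W^{\A,1}(\Omega)$ converge in $W^{k-1,1}(\Omega)$ to $u\in BV^\A(\Omega)$, then
\begin{equation}\label{eq:lsc}
\int_\Omega f(x,\jet u,\A^au)\,dx\le\liminf_{j\to\infty}\int_\Omega f(x,\jet u_j,\A u_j)\,dx.
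\end{equation}
\end{theorem}

No bound on $D^ku_j$ is assumed. Given (H1), condition (H2) follows from the local condition $f(x_0,y_0,z)-f(x,y,z)\le\eps(1+f(x,y,z))$ used in \cite{FL,FLMP}. Theorem~\ref{thm:meyers} thus replaces $1$-quasiconvexity by $k$-quasiconvexity in the result of \cite{FLMP}.

\begin{theorem}[General operators]\label{thm:lsc}
Let $\A$ have any order and assume \textup{(H1)} and \textup{(H2)}. Then \eqref{eq:lsc} holds for every sequence that is bounded in $W^{\A,1}(\Omega)$ and converges to $u$ in $W^{k-1,1}(\Omega)$.
\end{theorem}

The conclusion of Theorem~\ref{thm:lsc} fails for every first-order elliptic operator that is not complex-elliptic; see Example~\ref{ex:sharp}.

\subsection{Relaxation for first-order operators}
Let $k=1$. We denote by $S_u$ the approximate discontinuity set of $u$, by $u^\star$ the approximate limit outside $S_u$, and by $J_u$ the jump set, with normal $\nu_u$ and one-sided limits $u^\pm$. The Cantor part $\A^cu$ is the restriction of the singular part of $\A u$ to $\Omega\setminus J_u$. Let $f:\Omega\times V\times W\to[0,\infty)$ satisfy the following.
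\begin{enumerate}[label=(F\arabic*)]
\item $f(x,u,\cdot)$ is $\A$-quasiconvex, and $c|z|\le f(x,u,z)\le C(1+|z|)$ with $c>0$.
\item On each compact subset of $\Omega\times V$ there is a modulus of continuity $\omega$ with
$|f(x,u,z)-f(x',u',z)|\le\omega(|x-x'|+|u-u'|)(1+|z|)$.
\item The limit $f^\infty(x,u,z)=\lim_{t\to\infty}f(x,u,tz)/t$ exists.
\end{enumerate}
For $a,b\in V$ and a unit vector $\nu$, put
\[
K_f(x,a,b,\nu)=\inf\int_Qf^\infty(x,w(y),\A w(y))\,dy.
\]
The infimum runs over the unit cubes $Q$ centred at $0$ with two faces normal to $\nu$, and over the maps $w\in C^\infty(\R^n;V)$ that are $1$-periodic along the edges of $Q$ orthogonal to $\nu$, equal $a$ on $\{y\cdot\nu\ge\frac12\}$ and equal $b$ on $\{y\cdot\nu\le-\frac12\}$. The function $K_f$ is upper semicontinuous, hence Borel. For an open set $O\subset\Omega$ define
\[
\Fb(u;O)=\inf\Big\{\liminf_{j\to\infty}\int_Of(x,u_j,\A u_j)\,dx:\ u_j\in W^{\A,1}(O),\ u_j\to u\text{ in }L^1(O)\Big\}.
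\]

\begin{theorem}[Relaxation]\label{thm:relax}
Let $k=1$ and assume \textup{(F1)--(F3)}. For every $u\in BV^\A(\Omega)$,
\begin{align*}
\Fb(u;\Omega)={}&\int_\Omega f(x,u,\A^au)\,dx+\int_\Omega f^\infty\Big(x,u^\star,\frac{d\A^cu}{d|\A^cu|}\Big)\,d|\A^cu|\\
&+\int_{J_u}K_f(x,u^+,u^-,\nu_u)\,d\Ha.
\end{align*}
\end{theorem}

The second integral makes sense by the following auxiliary fact. It was proved for $BD$ in \cite{ACD} and for operators with a slicing property in \cite{ARs}, and it was conjectured in general in \cite{AS}. It is a by-product of our proof of the truncation theorem.

\begin{proposition}\label{prop:cont}
If $k=1$ and $u\in BV^\A(\Omega)$, then $|\A^cu|(S_u)=0$.
\end{proposition}

For the gradient, \cite{FM93} also allows the coercivity in (F1) to degenerate for some values of $u$. We obtain a result of that kind only for $\A=D^k$, in Theorem~\ref{thm:meyers}.

\begin{open}
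For which operators does Theorem~\ref{thm:meyers} hold as stated, with no bound on $\A u_j$?
\end{open}

\subsection{Truncation}
Let $M$ be the centred Hardy--Littlewood maximal operator. For a measure $\kappa$ and a map $w$ put
\[
M_1\kappa(x)=\sup_{r>0}\frac{|\kappa|(B_r(x))}{r^{n-1}},\qquad N[w]=M(D^{k-1}w)+M_1(\A w).
\]
We say that $\tilde w$ \emph{agrees} with $w$ on a set if $\jet\tilde w=\jet w$ and $\A\tilde w=\A w$ almost everywhere on it.

\begin{theorem}[Truncation]\label{thm:trunc}
For every $\eps>0$ there is $L=L(\A,\eps)\ge1$ with the following property. Let $w\in W^{\A,1}(\R^n)$ and the finite measure $\kappa\ge0$ have compact support, let $\lambda>0$, and put $\mathcal N=N[w]+M_1\kappa$. Then there are an open set $U$ with
\[
\{\mathcal N>L\lambda\}\subset U\subset\{\mathcal N>\lambda\}
\]
and a map $\tilde w\in W^{\A,1}(\R^n)$ that agrees with $w$ outside $U$, such that
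\[
\|D^{k-1}\tilde w\|_{L^\infty}\le L\lambda,\qquad\int_U|\A\tilde w|\le\eps\int_{\R^n}|\A w|.
\]
\end{theorem}

The point is the factor $\eps$. The usual Whitney extension gives only $\int_U|\A\tilde w|\le C\int_U|\A w|$, which is not small along a concentrating sequence. The measure $\kappa$ allows us to remove a further small set, and is used only for Theorem~\ref{thm:meyers}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the known results that we use and introduces conical potentials. Section~\ref{sec:flat} contains the main estimate and the proof of Proposition~\ref{prop:cont}. Theorem~\ref{thm:trunc} is proved in Section~\ref{sec:trunc}, Theorems~\ref{thm:meyers} and~\ref{thm:lsc} in Section~\ref{sec:lsc}, and Theorem~\ref{thm:relax} in Section~\ref{sec:relax}. Section~\ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
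Balls are open, $B_r=B_r(0)$, and $tB$ is the concentric dilate of a ball $B$. We identify integrable functions with measures and write $\|\kappa\|$ for the total mass of $\kappa$. We put $q=n/(n-1)$ and $I_1\kappa=|\cdot|^{1-n}*|\kappa|$. We fix a radial mollifier $\rho\ge0$, supported in $B_1$ and positive on $\overline{B_{1/2}}$, and set $\rho_t=t^{-n}\rho(\cdot/t)$. A \emph{cone} is a nonempty open set $\Gamma\subset\R^n\setminus\{0\}$ invariant under multiplication by nonzero reals. We write $\Gamma'\Subset\Gamma$ if $\overline{\Gamma'}\setminus\{0\}\subset\Gamma$. Up to the end of Section~\ref{sec:trunc}, the constants $c,C$ depend only on $\A$ and on the cones involved.

\subsection{Properties of complex-elliptic operators}
We use the following known facts.

\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item \emph{Order reduction} \cite[Appendix~A]{AS}. There is a first-order complex-elliptic operator $\B$ with $\B(D^{k-1}u)=(\A u,0)$ for all $u$. Its remaining components form the curl. For $k=1$ we take $\B=\A$. We denote its symbol by $\mathbb B$.

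\item \emph{Poincar\'e inequality} \cite{BDG,GR}. The kernel of $\A$ consists of polynomials of bounded degree. If $B$ is a ball of radius $r$ and $u\in BV^\A(B)$, there is $p\in\ker\A$ with
\[
\|D^{k-1}(u-p)\|_{L^q(B)}+\sum_{l<k}r^{l-k}\|D^l(u-p)\|_{L^1(B)}\le C|\A u|(B).
\]
The case $k>1$ follows from the case $k=1$ by (P1) and the classical Poincar\'e inequality.

\item \emph{Smith's formula} \cite{Smith}. There are $\ell\ge1$ and a homogeneous differential operator $\mathcal C$ with $D^\ell=\mathcal C\B$. For every cone $\Gamma$ there is a kernel $\mathcal K$, smooth away from $0$, homogeneous of degree $1-n$ and vanishing outside $\Gamma$, such that $z=\mathcal K*\B z$ for all compactly supported $z\in BV^\B(\R^n)$. The second statement follows from the first by averaging Taylor's formula of order $\ell$ over rays in $\Gamma$ and integrating by parts $\ell-1$ times.

\item \emph{One-sided limits} \cite[Section~2]{AS}. Let $k=1$, $u\in BV^\A(\Omega)$, and let $\Sigma\subset\Omega$ be a $C^1$ hypersurface with normal $\nu$. Then $u$ has one-sided approximate limits $u^\pm$ at $\Ha$-almost every point of $\Sigma$, and $\A u\mres\Sigma=\mathbb A(\nu)(u^+-u^-)\Ha\mres\Sigma$. The set $J_u$ is countably $\Ha$-rectifiable.

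\item \emph{Jump part} \cite[Corollary~3.5]{AR}, based on \cite{ADHR,AS}. Let $k=1$ and let $\Theta_u$ be the set of points with $\limsup_{r\to0}r^{1-n}|\A u|(B_r(x))>0$. Then
\[
\A u\mres\Theta_u=\A u\mres J_u=\mathbb A(\nu_u)(u^+-u^-)\Ha\mres J_u.
\]
\end{enumerate}

Since $\int_{B_7}|\rho_\delta*\mathcal K-\mathcal K|\le C\delta\log(2/\delta)$, (P3) gives
\begin{equation}\label{eq:moll}
\|\rho_\delta*z-z\|_{L^1}\le C\delta^{1/2}\|\B z\|\qquad\text{if $z$ is supported in $B_3$ and $0<\delta<1$.}
\end{equation}

The next lemma is due to \textsc{Arroyo-Rabasa} \cite{AR}. We include a different, elementary proof.

\begin{lemma}\label{lem:finite}
If $e\ne0$, then $e\in\im\mathbb B(\xi)$ for only finitely many unit vectors $\xi$.
\end{lemma}

\begin{proof}
Suppose that $\mathbb B(\xi_j)a_j=e$ for infinitely many pairwise non-parallel $\xi_j$. Choose a shortest nontrivial relation $\sum_{j\in I}c_j(x\cdot\xi_j)^\ell=0$, with $\ell$ as in (P3). The map $z=\sum_{j\in I}c_j(x\cdot\xi_j)^{\ell+1}a_j$ satisfies $\B z=0$. Hence $D^\ell z=0$, and $z=0$ by homogeneity. Differentiate this identity in a direction orthogonal to exactly one of the $\xi_j$, $j\in I$. Since all $a_j\neq0$, some component of the result is a shorter nontrivial relation, a contradiction.
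\end{proof}

\subsection{Conical potentials}
For a cone $\Gamma$ and a finite measure $\kappa$, define the lower semicontinuous function
\[
P_\Gamma\kappa(x)=\int_{\{y:\,x-y\in\Gamma\}}|x-y|^{1-n}\,d|\kappa|(y).
\]
Part (a) of the next lemma is a maximum principle of a type familiar from potential theory. Part (b) is the conical version of the continuity criterion in \cite{AS,Kohn}.

\begin{lemma}\label{lem:cone}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\Gamma'\Subset\Gamma$ and $\kappa$ is concentrated on $F$, then $P_{\Gamma'}\kappa\le C\sup_F(P_\Gamma\kappa+M_1\kappa)$ on $\R^n$.
\item Let $z\in BV^\B(\R^n)$ have compact support. Then $Mz\le C(P_\Gamma(\B z)+M_1(\B z))$. If $P_\Gamma(\B z)(x)<\infty$ and $|\B z|(B_r(x))=o(r^{n-1})$, then $x\notin S_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma'\Subset\Gamma$. There is $R\ge2$ such that the conditions $|x-x'|\le r$, $|y-x|\ge Rr$ and $x'-y\in\Gamma'$ imply $x-y\in\Gamma$. Therefore
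\begin{equation}\label{eq:split}
P_{\Gamma'}\kappa(x')\le CP_\Gamma\kappa(x)+\int_{B_{Rr}(x)}|x'-y|^{1-n}\,d|\kappa|(y)\qquad\text{if }|x-x'|\le r.
\end{equation}
For (a), lower semicontinuity settles the case $x'\in\overline F$. Otherwise take $r=2\dist(x',F)$ and $x\in F\cap B_r(x')$. The last integral in \eqref{eq:split} is then at most $CM_1\kappa(x)$.

For (b), take $\mathcal K$ as in (P3) for $\Gamma'$. Averaging \eqref{eq:split} over $x'\in B_r(x)$ gives
\[
M(\mathcal K*\kappa)(x)\le C\big(P_\Gamma\kappa(x)+M_1\kappa(x)\big),
\]
which proves the first claim. Apply this to $\kappa_s=\B z\mres B_s(x)$. The map $z-\mathcal K*\kappa_s$ is continuous near $x$; let $c_s$ be its value at $x$. Then
\[
\limsup_{r\to0}\fint_{B_r(x)}|z-c_s|\le C\big(P_\Gamma\kappa_s(x)+M_1\kappa_s(x)\big),
\]
and the right side tends to $0$ with $s$. So $c_s$ converges, and its limit is the approximate limit of $z$ at $x$.
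\end{proof}

\begin{definition}
A finite measure $\mu\ge0$ is \emph{$(\Gamma,\Lambda)$-tame} if $M_1\mu\le\Lambda$ and $P_\Gamma\mu\le\Lambda$ on all of $\R^n$.
\end{definition}

Let $\mu$ be such a measure. Fubini's theorem gives $\int P_\Gamma\kappa\,d\mu\le\Lambda\|\kappa\|$, and Vitali's covering lemma gives $\mu\{M_1\kappa>t\}\le C\Lambda\|\kappa\|/t$. By Lemma~\ref{lem:cone}(b), for compactly supported $z\in BV^\B(\R^n)$,
\begin{equation}\label{eq:weak}
P_\Gamma(\B z)<\infty\quad\mu\text{-a.e.},\qquad\mu\{Mz+M_1\kappa>t\}\le\frac{C\Lambda}t\big(\|\B z\|+\|\kappa\|\big).
\end{equation}

\subsection{Quasiconvex functions}\label{ss:qc}
An $\A$-quasiconvex function is convex along every direction in $\mathcal I$. If it has linear growth, it is therefore Lipschitz, with a constant that depends only on the growth bound and on $\A$. The defining inequality then extends to compactly supported $\varphi\in W^{\A,1}(B_1)$. We also use two further theorems.

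\textsc{De Philippis \& Rindler} \cite{DR} proved that $d\A u/d|\A u|\in\mathcal I$ almost everywhere for the singular part of $|\A u|$. Their result is applied here to the annihilator of $\A$ constructed in \cite{VS}. \textsc{Kirchheim \& Kristensen} \cite{KK} proved that if $g$ is positively $1$-homogeneous and convex along $\mathcal I$, and $e\in\mathcal I$, then there is a linear function $\Phi\le g$ with $\Phi(e)=g(e)$.

\section{Measures of almost constant direction}\label{sec:flat}

\begin{proposition}\label{prop:flat}
There is a finite family of cones, depending only on $\B$, and for every $\eps>0$ there are $\eta,\Lambda>0$, with the following property. Let $B$ be a ball of radius $r$, let $v\in BV^\B(2B)$, and put $m=|\B v|(2B)$. Suppose that
\[
m-e\cdot\B v(2B)\le\eta m\qquad\text{for some unit vector }e.
\]
Then there is a Borel set $F\subset B$ with $|\B v|(B\setminus F)\le\eps m$ such that $|\B v|\mres F$ is $(\Gamma,\Lambda mr^{1-n})$-tame for some $\Gamma$ in the family.
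\end{proposition}

The proof borrows three ideas. Step~2 combines positivity with a weak $L^1$ bound, as in \cite{DR}. The expression of a conical energy through $L^2$ norms of projections in Step~5 is used in \cite{MO,CT}. The absorption of the transversal part in that step is in the spirit of \cite{DPR}.

\begin{proof}
By scaling, let $B=B_1$ and $m=1$. Subtract from $v$ the polynomial given by (P2) for $\B$. Fix $\zeta\in C_c^\infty(B_2;[0,1])$ with $\zeta=1$ on $B_1$, and write
\begin{equation}\label{eq:dec}
\B(\zeta v)=e\sigma+g+h,\qquad\sigma=\zeta|\B v|,\quad g=\zeta(\B v-e|\B v|),\quad h=\mathbb B(\nabla\zeta)v.
\end{equation}
Then $\|\sigma\|\le1$ and $\|h\|_{L^q}\le C$. The Cauchy--Schwarz inequality gives $\|g\|\le\gamma:=(2\eta)^{1/2}$, and we assume $\gamma\le1$. We denote by $\pi_\omega$ the orthogonal projection onto $\omega^\perp$, and also the push-forward by it.

\smallskip\emph{Step 1. Choice of the cone.}
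Let $\Pi(\xi)$ be the orthogonal projection onto $(\im\mathbb B(\xi))^\perp$. It is smooth and even in $\xi\ne0$. By Lemma~\ref{lem:finite}, for each unit vector $e_0$ there is a direction $\omega_0$ such that $\Pi(\xi)e_0\ne0$ for all nonzero $\xi\in\omega_0^\perp$. Hence there is a cone $\Gamma_0\ni\omega_0$ such that $|\Pi(\xi)e|\ge c$ for all $e$ near $e_0$ and all nonzero $\xi$ in
\[
\Xi=\bigcup\big\{\omega^\perp:\ \omega\in\overline{\Gamma_0}\setminus\{0\}\big\}.
\]
By compactness, finitely many such cones serve for all $e$, with uniform constants. We also fix cones $\Gamma_2\Subset\Gamma_1\Subset\Gamma_0$.

Take the Fourier transform of \eqref{eq:dec} and multiply by $\Pi(\xi)e$. This gives
\begin{equation}\label{eq:mult}
\hat\sigma=\mathfrak m\cdot(\hat g+\hat h)\quad\text{on }\Xi\setminus\{0\},\qquad\mathfrak m(\xi)=-\frac{\Pi(\xi)e}{|\Pi(\xi)e|^2}.
\end{equation}
The symbol $\mathfrak m$ is real, even, $0$-homogeneous and smooth near $\Xi\setminus\{0\}$.

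\smallskip\emph{Step 2. The density of $\sigma$.}
Let $\pi=\pi_{\omega_0}$. We claim that, for every open $E\subset\omega_0^\perp$,
\begin{equation}\label{eq:proj}
\pi\sigma(E)\le C\big(\gamma^{1/(n+1)}+|E|^{1/n}\big).
\end{equation}
Restricting \eqref{eq:mult} to $\omega_0^\perp$ gives $\pi\sigma=G+H$, where $G=\mathfrak m(D)\pi g$ and $H=\mathfrak m(D)\pi h$. After mollifying, we may assume that $\pi\sigma$ and $\pi g$ are smooth. The Calder\'on--Zygmund estimates give $\|H\|_{L^q}\le C$ and $|\{|G|>s\}|\le C\gamma/s$.

Let $\chi\ge0$ be a fixed smooth cut-off on $\omega_0^\perp$, equal to $1$ on the ball of radius $3$. Since $\mathfrak m(D)\chi$ is bounded, $|\int\chi G|\le C\gamma$. Since $\pi\sigma\ge0$, the negative part of $G$ satisfies $G^-\le|H|$. Thus
\[
\int\chi G^-\le Cs+\int_{\{|G|>s\}}|H|\le Cs+C(\gamma/s)^{1/n}.
\]
Taking $s=\gamma^{1/(n+1)}$ gives $\int\chi|G|\le C\gamma^{1/(n+1)}$, and \eqref{eq:proj} follows from H\"older's inequality for $H$.

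We have $M_1\sigma\le C\,M(\pi\sigma)\circ\pi$. Hence \eqref{eq:proj} and the weak type of $M$ give, for $\Lambda_0\ge1$,
\begin{equation}\label{eq:dens}
\sigma\{M_1\sigma>\Lambda_0\}\le C\big(\gamma^{1/(n+1)}+\Lambda_0^{-1/n}\big).
\end{equation}

\smallskip\emph{Step 3. A good set and a regularization.}
Let $\mathcal D$ be the union of $3^n$ shifted dyadic systems, such that each ball lies in a cube of $\mathcal D$ of comparable size. Let $\vartheta>0$ be a small constant, to be fixed in Step~5 in terms of $\B$ alone. Let $F_0$ be the set of $x\in B_2$ such that $M_1\sigma(x)\le\Lambda_0$ and
\[
|g|(Q)\le\vartheta\sigma(Q)\qquad\text{for every $Q\in\mathcal D$ containing $x$.}
\]
The union of the cubes that violate this inequality has $\sigma$-measure at most $3^n\gamma/\vartheta$. By \eqref{eq:dens}, we can choose $\Lambda_0$ and $\eta$, depending on $\eps$, so that $\sigma(\R^n\setminus F_0)\le\eps/2$. We may assume that $F_0\ne\emptyset$.

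Fix $s\in(0,1)$ and put $d(y)=s+\dist(y,F_0)$ and $B^y=B_{d(y)/4}(y)$. For a measure $\kappa$ on $B_2$, define the bounded, compactly supported function
\[
\kappa^\sharp=\int\frac{\mathbf 1_{B^y}}{|B^y|}\,d\kappa(y).
\]
If $r\ge d(x)/3$, then $B_r(x)$ lies in a ball of radius $4r$ centred in $F_0$, so $\sigma(B_r(x))\le C\Lambda_0r^{n-1}$. If $x\in B^y$, then $\frac34d(y)\le d(x)\le\frac54d(y)$. It follows that
\begin{equation}\label{eq:growth}
\sigma^\sharp(x)\le C\Lambda_0/d(x),\qquad\sigma^\sharp(B_r(x))\le C\Lambda_0r^{n-1}\qquad\text{for all }x\text{ and }r.
\end{equation}
Indeed, the second bound follows from the first if $r\le d(x)/2$, and otherwise $\sigma^\sharp(B_r(x))\le\sigma(B_{2r}(x))$.

Let $Z$ be any kernel with $|Z(x)|\le C|x|^{1-n}$ and $|\nabla Z(x)|\le C|x|^{-n}$. The oscillation of $Z*\sigma^\sharp$ on $B^y$ is at most $C\Lambda_0$. To see this, use the first bound in \eqref{eq:growth} on $2B^y$, and the second one together with the bound on $\nabla Z$ outside $2B^y$. Moreover, the function $x\mapsto r^{1-n}\sigma^\sharp(B_r(x))$ is bounded by $C\Lambda_0$ and has integral at most $Cr$. Its $L^n$ norm is thus at most $C\Lambda_0r^{1/n}$, which is summable over dyadic $r\le8$. These two observations give
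\begin{equation}\label{eq:errors}
\Big|\int Z*\sigma^\sharp\,d(\kappa-\kappa^\sharp)\Big|\le C\Lambda_0\|\kappa\|,\qquad\|Z*\sigma^\sharp\|_{L^n(B_2)}\le C\Lambda_0.
\end{equation}

\smallskip\emph{Step 4. The transversal part is small in projection.}
We claim that, for every direction $\omega$,
\begin{equation}\label{eq:small}
\big\|\pi_\omega(|g|^\sharp)\big\|_{L^2}\le C\vartheta\,\|\pi_\omega\sigma^\sharp\|_{L^2}.
\end{equation}
For $0\le\varphi\in L^2(\omega^\perp)$ put
\[
\varphi_1(y)=\fint_{B^y}\varphi\circ\pi_\omega,\qquad\varphi_2(y)=\fint_{B^y}(M\varphi)\circ\pi_\omega.
\]
For $y\in B_2$ choose $Q_y\in\mathcal D$ that contains $B_{d(y)}(y)$ and has side at most $Cd(y)$. This cube meets $F_0$, so $|g|(Q_y)\le\vartheta\sigma(Q_y)$. If $y'\in Q_y$, then $B^{y'}\subset B_{Cd(y)}(y)$, and on the latter ball $(M\varphi)\circ\pi_\omega\ge c\varphi_1(y)$. Hence $\varphi_2\ge c\varphi_1(y)$ on $Q_y$.

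Cover $B_2\cap\{\varphi_1>t\}$ by the cubes $Q_y$ of its points, and keep the maximal ones in each system. This gives $|g|\{\varphi_1>t\}\le3^n\vartheta\,\sigma\{\varphi_2>ct\}$. Integrating in $t$,
\[
\int\varphi\,\pi_\omega(|g|^\sharp)=\int\varphi_1\,d|g|\le C\vartheta\int\varphi_2\,d\sigma=C\vartheta\int M\varphi\;\pi_\omega\sigma^\sharp.
\]
The $L^2$ bound for $M$ now yields \eqref{eq:small}.

\smallskip\emph{Step 5. The conical energy.}
Let $\psi\ge0$ be a smooth even function on the unit sphere, supported in $\Gamma_0$ and equal to $1$ on $\Gamma_1$. Put $\Psi(x)=|x|^{1-n}\psi(x/|x|)$. In polar coordinates, $\Psi$ is a positive superposition of length measures on lines in $\Gamma_0$. Hence $\hat\Psi\ge0$ is supported in $\Xi$. For bounded, compactly supported $a$,
\[
\mathcal E(a):=\int(\Psi*a)\cdot a=\frac12\int_{\mathbb S^{n-1}}\psi(\omega)\|\pi_\omega a\|_{L^2}^2\,d\omega=(2\pi)^{-n}\int\hat\Psi|\hat a|^2.
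\]
The function $\mathfrak m\hat\Psi$ is smooth away from $0$ and homogeneous of degree $-1$. It is therefore the Fourier transform of a real even kernel $Z$ that is smooth away from $0$ and homogeneous of degree $1-n$. By \eqref{eq:mult}, $\Psi*\sigma=Z*(g+h)$. Integrating this identity against $\sigma^\sharp$ gives
\[
\int\Psi*\sigma^\sharp\,d\sigma=\int Z*\sigma^\sharp\cdot dg+\int Z*\sigma^\sharp\cdot h\,dx.
\]
Use \eqref{eq:errors} to replace $\sigma$ by $\sigma^\sharp$, to replace $g$ by $g^\sharp$, and to bound the last term. Then use Plancherel's theorem, the bound on $\mathfrak m$, and \eqref{eq:small}. We obtain
\[
\mathcal E(\sigma^\sharp)\le C\,\mathcal E(\sigma^\sharp)^{1/2}\mathcal E(g^\sharp)^{1/2}+C\Lambda_0\le C\vartheta\,\mathcal E(\sigma^\sharp)+C\Lambda_0.
\]
Since $\mathcal E(\sigma^\sharp)$ is finite, we can fix $\vartheta$ so that $\mathcal E(\sigma^\sharp)\le C\Lambda_0$, uniformly in $s$.

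Let $\sigma_0=\sigma\mres F_0$. Then $\sigma_0^\sharp\le\sigma^\sharp$, and $\sigma_0^\sharp$ converges weakly to $\sigma_0$ as $s\to0$. The kernel of $P_{\Gamma_1}$ is lower semicontinuous, so $\int P_{\Gamma_1}\sigma_0\,d\sigma_0\le C\Lambda_0$.

\smallskip\emph{Step 6. Conclusion.}
Let $F=\{x\in F_0\cap B_1:P_{\Gamma_1}\sigma_0(x)\le\Lambda_1\}$, where $\Lambda_1=2C\Lambda_0/\eps$ with the constant of the last estimate. By Chebyshev's inequality, $\sigma(B_1\setminus F)\le\eps$. A ball that meets $F$ lies in a ball of twice its radius centred in $F$, so $M_1(\sigma\mres F)\le C\Lambda_0$ everywhere. By Lemma~\ref{lem:cone}(a), $P_{\Gamma_2}(\sigma\mres F)\le C(\Lambda_0+\Lambda_1)$ everywhere. Since $\sigma=|\B v|$ on $B_1$, the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cont}}
Put $\mu=\A u$ and $E=S_u\setminus\Theta_u$. By (P5) it suffices to show that $|\mu|(E)=0$. Suppose not. Since $\Le(E)=0$, there is a point $x_0$ at which $E$ has $|\mu|$-density one, which is a Lebesgue point of $d\mu/d|\mu|$, and at which $r^{-n}|\mu|(B_r(x_0))\to\infty$. The last property gives arbitrarily small balls $B$ centred at $x_0$ with $|\mu|(2B)\le2^{n+1}|\mu|(B)$.

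On a small enough such ball, Proposition~\ref{prop:flat} applies with $\eps=2^{-n-3}$. It gives a tame measure $|\mu|\mres F$ with $|\mu|(F\cap E)>0$. Apply \eqref{eq:weak} and Lemma~\ref{lem:cone}(b) to $\zeta u$, where $\zeta\in C_c^\infty(\Omega)$ equals $1$ on $2B$. They show that $|\mu|$-almost no point of $F\setminus\Theta_u$ belongs to $S_u$, a contradiction. \qed

\section{Proof of the truncation theorem}\label{sec:trunc}

\subsection{Smoothing on an open set}
For a bounded open set $U$ we fix a Whitney covering by balls $B_i=B_{r_i}(x_i)$ with $r_i=\dist(x_i,U^c)/100$. The balls $10B_i$ have bounded overlap and are locally finite in $U$. We also fix $\chi_i\in C_c^\infty(B_i;[0,1])$ with $\sum_i\chi_i=\mathbf 1_U$ and $|D^l\chi_i|\le Cr_i^{-l}$ for $l\le k$.

Let $0<\delta<1/2$ and $t_i=\delta r_i$. For $w\in W^{\A,1}(\R^n)$, let $p_i$ be the polynomial of (P2) on $3B_i$. Adapting the approximation of \textsc{Anzellotti \& Giaquinta} \cite{AG}, we put
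\[
T_Uw=w+\sum_i\chi_ia_i,\qquad a_i=\rho_{t_i}*(w-p_i)-(w-p_i).
\]
The variation lost to cancellation is measured by
\[
\Delta_U(w)=\sum_i\int\chi_i\big(\rho_{t_i}*|\A w|-|\rho_{t_i}*\A w|\big)\ge0.
\]

\begin{lemma}\label{lem:smooth}
The map $T_Uw$ belongs to $W^{\A,1}(\R^n)$ and agrees with $w$ outside $U$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\A T_Uw\|\le(1+C\delta^{1/2})\|\A w\|-\Delta_U(w)$;
\item $N[T_Uw]\le CN[w]$ on $U^c$;
\item $\|D^{k-1}T_Uw\|_{L^\infty}\le C\delta^{-n}\sup_{U^c}N[w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:moll}, rescaled, to a cut-off of $D^{k-1}(w-p_i)$. Together with (P2) this gives
\begin{equation}\label{eq:ai}
\sum_{l<k}r_i^{l-k}\|D^la_i\|_{L^1(B_i)}\le C\delta^{1/2}\int_{3B_i}|\A w|.
\end{equation}
Hence the series converges in $W^{\A,1}$, and
\[
\A T_Uw=\mathbf 1_{U^c}\A w+\sum_i\chi_i\,\rho_{t_i}*\A w+\sum_iR_i,
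\]
where $R_i$ is supported in $B_i$ and $\|R_i\|\le C\delta^{1/2}\int_{3B_i}|\A w|$. Since $|\rho_{t_i}*\chi_i-\chi_i|\le C\delta\mathbf 1_{2B_i}$, we have $\sum_i\int\chi_i\,\rho_{t_i}*|\A w|\le(1+C\delta)\int_U|\A w|$. This proves (a).

If $x\notin U$ and $B_i$ meets $B_r(x)$, then $r_i\le r$ and $3B_i\subset B_{2r}(x)$. Therefore
\[
\int_{B_r(x)}\Big(|\A T_Uw|+r^{-1}|D^{k-1}(T_Uw-w)|\Big)\le C\int_{B_{2r}(x)}|\A w|,
\]
which proves (b).

Let $S=\sup_{U^c}N[w]$. Outside $U$ we have $|D^{k-1}w|\le S$ almost everywhere. On $B_i$,
\[
T_Uw-p_i=\sum_j\chi_j\big(p_j-p_i+\rho_{t_j}*(w-p_j)\big).
\]
Suppose that $B_j$ meets $B_i$. By (P2) and the equivalence of norms on polynomials, the derivatives of order $l<k$ of the bracket are bounded on $B_j$ by
\[
C\delta^{-n}r_i^{k-l-n}\int_{10B_i}|\A w|\le C\delta^{-n}r_i^{k-1-l}S.
\]
Likewise $|D^{k-1}p_i|\le CS$ on $B_i$. This proves (c).
\end{proof}

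\subsection{Proof of Theorem~\ref{thm:trunc}}
We smooth $w$ successively on many superlevel sets of $\mathcal N$ and select a step at which little variation is lost. The selection is De Giorgi's averaging argument. That a small loss of mass forces an almost constant direction is a principle we take from the martingale model in \cite{ASW}.

Let $\eta,\Lambda$ be given by Proposition~\ref{prop:flat} for $\eps$. We will choose an integer $J$, then $\delta$, and then a ratio $A>1$. Put
\[
\lambda_i=A^i\lambda,\qquad U_i=\{\mathcal N>\lambda_i\},\qquad i=0,\dots,J.
\]
By Lemma~\ref{lem:cone}(b),
\begin{equation}\label{eq:riesz}
\mathcal N\le CI_1(|\A w|+\kappa),
\end{equation}
so these open sets are bounded.

\smallskip\emph{Step 1. Choice of the level.}
Define $w_{J+1}=w$ and $w_i=T_{U_i}w_{i+1}$ for $i=J,\dots,0$. Then $w_i$ agrees with $w$ outside $U_i$. If $\delta$ is small in terms of $J$, Lemma~\ref{lem:smooth}(a) gives $\|\A w_i\|\le2\|\A w\|$ for all $i$, and $\sum_{i<J}\Delta_{U_i}(w_{i+1})\le4\|\A w\|$. Fix $i<J$ with
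\begin{equation}\label{eq:pigeon}
\Delta_{U_i}(w_{i+1})\le4\|\A w\|/J,
\end{equation}
and put $\tilde w=w_{i+1}$ and $U=U_{i+1}$. Parts (b) and (c) of Lemma~\ref{lem:smooth} give
\[
\|D^{k-1}\tilde w\|_{L^\infty}\le C^{J+1}\delta^{-n}A^J\lambda.
\]
It remains to estimate $\int_U|\A\tilde w|$.

\smallskip\emph{Step 2. The set $U$ is small in each Whitney ball of $U_i$.}
Let $B_l$ be a Whitney ball of $U_i$. Let $\zeta$ be a standard cut-off, equal to $1$ on $3B_l$ and supported in $4B_l$. Put
\[
z=\zeta D^{k-1}w,\qquad\kappa'=(|\A w|+\kappa)\mres3B_l.
\]
There is a point at distance $100r_l$ from $x_l$ at which $\mathcal N\le\lambda_i$. This has two consequences. First, $\|\B z\|+\|\kappa'\|\le C\lambda_ir_l^{n-1}$. Second, at a point of $2B_l$, the radii larger than $r_l$ contribute at most $C\lambda_i$ to the suprema that define $\mathcal N$. So, if $A$ is large, $Mz+M_1\kappa'>A\lambda_i/4$ on $U\cap2B_l$. By \eqref{eq:weak}, every measure $\mu$ that is $(\Gamma,\Lambda')$-tame, with $\Gamma$ from the family in Proposition~\ref{prop:flat}, satisfies
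\begin{equation}\label{eq:Usmall}
\mu(U\cap2B_l)\le C\Lambda'r_l^{n-1}/A.
\end{equation}

\smallskip\emph{Step 3. A local estimate.}
Let $x\in B_l$, $t=t_l$, $B=B_{t/4}(x)$ and $m=\int_{2B}|\A\tilde w|$. Put
\[
\beta_l(x)=\rho_t*|\A\tilde w|(x)-|\rho_t*\A\tilde w(x)|.
\]
Choose a unit vector $e$ with $e\cdot\rho_t*\A\tilde w(x)=|\rho_t*\A\tilde w(x)|$. Since $\rho$ is bounded below on $B_{1/2}$,
\[
\int_{2B}\big(|\A\tilde w|-e\cdot\A\tilde w\big)\le Ct^n\beta_l(x).
\]
If the left side exceeds $\eta m$, then $m\le C\eta^{-1}t^n\beta_l(x)$. Otherwise, by (P1), Proposition~\ref{prop:flat} applies to $D^{k-1}\tilde w$, and we can use \eqref{eq:Usmall} with $\Lambda'=\Lambda m(t/4)^{1-n}$. In both cases,
\[
\int_{U\cap B}|\A\tilde w|\le\Big(\eps+\frac{C\Lambda\delta^{1-n}}A\Big)\int_{2B}|\A\tilde w|+\frac C\eta\,t^n\beta_l(x).
\]

\smallskip\emph{Step 4. Summation.}
Multiply the last inequality by $\chi_l(x)/|B_{t_l/4}|$, integrate in $x$, and sum over $l$. We have $U\subset U_i$, and $\sum_l\fint_{B_{t_l/4}(y)}\chi_l\ge1-C\delta\ge\frac12$ for $y\in U_i$ when $\delta$ is small. With \eqref{eq:pigeon}, this gives
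\[
\int_U|\A\tilde w|\le C\Big(\eps+\frac{\Lambda\delta^{1-n}}A+\frac1{\eta J}\Big)\|\A w\|.
\]
Choose $J\ge1/(\eta\eps)$, then $\delta$ as above, and then $A$ large. The right side becomes at most $C\eps\|\A w\|$. Since $C$ does not depend on $\eps$, the theorem follows. \qed

\subsection{Truncation of sequences}

\begin{corollary}\label{cor:seq}
Let $O'\Subset O$ be bounded open sets, let $(w_j)$ be bounded in $W^{\A,1}(O)$, and let $\Lambda_j\to\infty$. Let $\kappa_j\ge0$ be measures of bounded mass, supported in a fixed ball. Then there are open sets $U_j$ and maps $\tilde w_j\in W^{\A,1}(O')$ that agree with $w_j$ on $O'\setminus U_j$, such that
\[
|U_j|+\int_{U_j\cap O'}|\A\tilde w_j|+\|\tilde w_j-w_j\|_{W^{k-1,1}(O')}\to0.
\]
For large $j$, we have $|\jet w_j|+M_1\kappa_j\le\Lambda_j$ almost everywhere on $O'\setminus U_j$.
\end{corollary}

\begin{proof}
Multiply $w_j$ by a fixed cut-off in $C_c^\infty(O)$ that equals $1$ on $O'$. Apply Theorem~\ref{thm:trunc} with $\eps_j\to0$ and $\lambda_j\to\infty$ chosen so slowly that $L(\A,\eps_j)\lambda_j=o(\Lambda_j)$. By \eqref{eq:riesz} and the weak type of $I_1$, the sets $U_j$ lie in a fixed ball and $|U_j|\to0$. By (P3),
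\[
\|D^{k-1}(\tilde w_j-w_j)\|_{L^1}\le C\int_{U_j}I_1\big(\A(\tilde w_j-w_j)\big)\le C|U_j|^{1/n}.
\]
All the maps are supported in a fixed ball. Hence this estimate, and the $L^\infty$ bound on $D^{k-1}\tilde w_j$, pass to the lower derivatives.
\end{proof}

\section{Proofs of the lower semicontinuity theorems}\label{sec:lsc}

From now on, constants may also depend on the integrand and on the sequence under consideration.

\subsection{A Poincar\'e inequality with holes}
The following variant of the inequality of \textsc{De Giorgi, Carriero \& Leaci} \cite{DCL} is needed only for Theorem~\ref{thm:meyers}.

\begin{lemma}\label{lem:holes}
There are $c_1,C>0$, depending only on $n,k,V$, with the following property. Let $B$ be a ball of radius $r$, let $\phi\in C^\infty(\overline B;V)$, and let $H\subset B$ be open, with
\[
r^{-n}|H|+r^{1-n}\Ha(B\cap\partial H)\le c_1.
\]
If $m>\int_{B\setminus H}|D^k\phi|$, there is a polynomial $p$ of degree less than $k$ such that
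\[
|D^l(\phi-p)|\le Cr^{k-l-n}m\qquad\text{for all }l<k
\]
outside a subset of $B$ of measure at most $10^{-n}|B|$.
\end{lemma}

\begin{proof}
Let $r=1$, and call $|H|+\Ha(B\cap\partial H)$ the size of $H$. Suppose that $H$ has size at most a small number $s$. Let $v$ be a smooth scalar function with $\int_{B\setminus H}|\nabla v|<m'$, and let $a$ be a median of $v$ on $B$. By the coarea formula there is $t\in(0,m'/s)$ with $\Ha(\{|v-a|=t\}\setminus H)\le s$. Each of the two sets $H\cup\{\pm(v-a)>t\}$ has perimeter at most $2s$ in $B$ and measure at most $|B|/2+s$. By the relative isoperimetric inequality, their union has size at most $Cs$. Outside this union, $|v-a|\le m'/s$.

Apply this successively to the components of $D^{k-1}\phi$, enlarging $H$ each time, and subtract from $\phi$ the homogeneous polynomial whose derivatives of order $k-1$ are the medians. Repeat with the derivatives of order $k-2$ of the difference, and so on. The number of steps is bounded, so the final set has size at most $Cc_1$.
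\end{proof}

\subsection{Jensen's inequality away from large values}

\begin{lemma}\label{lem:jensen}
Let $g\ge0$ be $\A$-quasiconvex with linear growth, and let $z_0\in W$. Let $\phi_j\in W^{\A,1}(B_4)$ tend to $0$ in $W^{k-1,1}(B_4)$, let $\Lambda_j\to\infty$, and put $G_j=\{|\jet\phi_j|\le\Lambda_j\}$. Assume that either
\[
\textup{(a)}\ \ \sup_j\int_{B_4}|\A\phi_j|<\inf\emptyset,\qquad\text{or}\qquad\textup{(b)}\ \ \A=D^k\ \text{ and }\ \sup_j\int_{G_j}|D^k\phi_j|<\infty,
\]
where $\inf\emptyset=\infty$. Then $\liminf_j\int_{B_1\cap G_j}g(z_0+\A\phi_j)\ge|B_1|\,g(z_0)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Case} (a). Let $\tilde\phi_j$ be given by Corollary~\ref{cor:seq} with $O'=B_1$. Since $g\ge0$ has linear growth,
\begin{equation}\label{eq:compare}
\int_{B_1\cap G_j}g(z_0+\A\phi_j)\ge\int_{B_1}g(z_0+\A\tilde\phi_j)-o(1).
\end{equation}
The sequence $\tilde\phi_j$ is bounded in $W^{\A,1}(B_1)$ and tends to $0$ in $W^{k-1,1}(B_1)$. Take $J$ disjoint concentric annuli in $B_1\setminus B_{1-1/J}$. For each $j$, one of them carries at most $C/J$ of $|\A\tilde\phi_j|$. Cut $\tilde\phi_j$ off across that annulus and use the result as a test function for quasiconvexity. This gives
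\[
|B_1|\,g(z_0)\le\int_{B_1}g(z_0+\A\tilde\phi_j)+C/J+o(1).
\]
Let $j\to\infty$ and then $J\to\infty$.

\smallskip\emph{Step 2. Case} (b)\emph{: the holes.}
By approximation in $W^{k,1}$, at the price of halving $\Lambda_j$, we may assume that $\phi_j$ is smooth. We drop the index $j$ and take it large. The function $b=|\jet\phi|$ satisfies $\int_G|\nabla b|\le C$. By the coarea formula and Sard's theorem for $b^2$, it has a regular value $s\in(\Lambda/2,\Lambda)$ such that
\[
\varkappa=\Ha\mres\{b=s\}\qquad\text{has mass at most }C/\Lambda.
\]
The open set $H=\{b>s\}$ has measure at most $C/\Lambda$. Let $c_0>0$ be a small constant and let $U=\{M_1\varkappa>c_0\}$. By the weak type of $I_1$, $|U|\to0$.

Let $x\in B_3\setminus U$ and $r\le1$. By the relative isoperimetric inequality, the ratio $|H\cap B_r(x)|/|B_r|$ is either at most $Cc_0$ or at least $1-Cc_0$. The ratio is continuous in $r$ and small at $r=1$, so the first alternative always holds. In particular $x\notin H$. Also $x\notin\{b=s\}$, because this set is a smooth hypersurface and $c_0$ is small. Thus $\overline H\cap B_3\subset U$.

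\smallskip\emph{Step 3. Case} (b)\emph{: filling the holes.}
Consider the Whitney balls $B_i$ of $U$ that meet $B_2$. Their radii tend to $0$ uniformly, so each $3B_i$ lies in a ball of radius $103r_i\le1$ centred in $B_3\setminus U$. If $c_0$ is small, Lemma~\ref{lem:holes} therefore applies on $3B_i$, with
\[
m_i=|B_i|+\int_{3B_i\setminus H}|D^k\phi|.
\]
It gives polynomials $p_i$. Since $\overline H\cap\overline{B_{5/2}}$ is a compact subset of $U$, only finitely many of the balls $3B_i$ meet $H$. On the others we take $p_i$ from the classical Poincar\'e inequality. By Chebyshev's inequality, these also satisfy the conclusion of the lemma, with a larger constant. Then
\[
\hat\phi=\phi+\sum_i\chi_i(p_i-\phi)
\]
converges in $W^{k,1}(B_2)$ and agrees with $\phi$ outside $U$.

If $B_i$ meets $B_{i'}$, the estimates of Lemma~\ref{lem:holes} for both balls hold on at least half of a ball of radius $r_i$. A polynomial of bounded degree is controlled on a ball by its supremum on any half of it. Hence
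\[
|D^l(p_i-p_{i'})|\le Cr_i^{k-l-n}(m_i+m_{i'})\qquad\text{on }B_i.
\]
On $B_i\cap B_2$ we have $D^k\hat\phi=\sum_{i'}D^k(\chi_{i'}(p_{i'}-p_i))$. Summing over $i$ gives
\[
\int_{B_2}|D^k\hat\phi|\le C+C\int_{B_4\setminus H}|D^k\phi|\le C.
\]
Since also $\hat\phi_j\to0$ in measure, Poincar\'e's inequality and Rellich's theorem show that $\hat\phi_j\to0$ in $W^{k-1,1}(B_2)$.

Now apply Corollary~\ref{cor:seq} to $\hat\phi_j$, with the measures $\kappa_j=\Lambda_j\varkappa_j$ and the levels $c_0\Lambda_j$. Outside the resulting exceptional set we have $M_1\varkappa_j\le c_0$. There the truncated map $\tilde\phi_j$ agrees with $\phi_j$, and $|\jet\phi_j|\le\Lambda_j$. So \eqref{eq:compare} holds, and we conclude as in Step~1.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:meyers} and~\ref{thm:lsc}}
We follow the blow-up method of \cite{FM92}. Pass to a subsequence that realizes the lower limit, which we may assume finite. We may also assume that the measures $f(x,\jet u_j,\A u_j)\Le$ converge weakly-$*$ to a measure $\varpi$. For Theorem~\ref{thm:lsc} we assume in addition that $|\A u_j|$ converges weakly-$*$ to a measure $\varpi'$. It suffices to prove, for almost every $x_0$, that
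\begin{equation}\label{eq:bulk}
\frac{d\varpi}{d\Le}(x_0)\ge g(z_0),\qquad\text{where }g=f(x_0,\jet u(x_0),\cdot),\quad z_0=\A^au(x_0).
\end{equation}
We may suppose that $g\not\equiv0$, that $x_0$ is a Lebesgue point of $\jet u$, that $\varpi$ and $\varpi'$ have finite densities at $x_0$, and that $|\A u-z_0\Le|(B_r(x_0))=o(r^n)$.

Let $r_j\to0$. Since $\mathcal I$ spans $W$, there is a polynomial $P_0$ of degree at most $k$ with $\A P_0=z_0$. Apply (P2) to $u-P_0$ on $B_{4r_j}(x_0)$. This gives polynomials $P_j$ of bounded degree with $\A P_j=z_0$ and
\[
r_j^{-k}(u-P_j)(x_0+r_j\,\cdot)\to0\qquad\text{in }W^{k-1,1}(B_4).
\]
By the equivalence of norms on polynomials, $\jet P_j\to\jet u(x_0)$ uniformly on $B_{4r_j}(x_0)$.

Choose indices $h_j$ so large that $\phi_j=r_j^{-k}(u_{h_j}-P_j)(x_0+r_j\,\cdot)$ also tends to $0$ in $W^{k-1,1}(B_4)$, and that the rescaled energy densities $e_j=f(\cdot,\jet u_{h_j},\A u_{h_j})(x_0+r_j\,\cdot)$ satisfy
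\[
\limsup_j\fint_{B_1}e_j\le\frac{d\varpi}{d\Le}(x_0),\qquad\sup_j\int_{B_4}e_j<\infty.
\]
For Theorem~\ref{thm:lsc}, the finite density of $\varpi'$ lets us also arrange (a) of Lemma~\ref{lem:jensen}.

On $G_j=\{|\jet\phi_j|\le r_j^{-1/2}\}$, the rescaled $\jet u_{h_j}$ is uniformly close to $\jet u(x_0)$. So (H2) gives
\[
e_j\ge g(z_0+\A\phi_j)-o(1)\,(1+|\A\phi_j|)\qquad\text{on }G_j.
\]
For Theorem~\ref{thm:meyers}, this inequality and the coercivity of $g$ give (b) of Lemma~\ref{lem:jensen}. In both cases the error term has vanishing integral over $G_j$, and the lemma yields \eqref{eq:bulk}. \qed

\section{Proof of the relaxation theorem}\label{sec:relax}

Let $k=1$, $\mu=\A u$ and $e=d\mu/d|\mu|$. By Section~\ref{ss:qc}, $f$ and $f^\infty$ are Lipschitz in $z$, uniformly in $(x,u)$, and convex along $\mathcal I$. By (F2), (F3) and the Arzel\`a--Ascoli theorem, as $t\to\infty$,
\begin{equation}\label{eq:rec}
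|t^{-1}f(x,v,tz)-f^\infty(x,v,z)|\le o(1)(1+|z|),\qquad\text{locally uniformly in }(x,v).
\end{equation}
The three terms of the formula live on mutually singular measures, so we compare densities with respect to each of them. Apart from the use of Corollary~\ref{cor:seq}, Proposition~\ref{prop:cont} and (P4), the scheme is that of \cite{FM93}.

\subsection{The lower bound}
Let $u_j\to u$ in $L^1(\Omega)$ have bounded energy. By (F1), the sequence is bounded in $W^{\A,1}(\Omega)$. We may assume that $f(x,u_j,\A u_j)\Le$ converges weakly-$*$ to a measure $\varpi$. The required bound on $d\varpi/d\Le$ is \eqref{eq:bulk}.

\smallskip\emph{Step 1. Cantor points.}
For $|\A^cu|$-almost every $x_0$, the following hold:
\begin{itemize}
\item $x_0\notin S_u\cup\Theta_u$, by Proposition~\ref{prop:cont} and (P5);
\item $x_0$ is a Lebesgue point of $e$, and $e_0=e(x_0)\in\mathcal I$;
\item $r^{-n}|\mu|(B_r(x_0))\to\infty$;
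\item $\big|\varpi-d_0|\mu|\big|(B_r(x_0))=o\big(|\mu|(B_r(x_0))\big)$, where $d_0=\frac{d\varpi}{d|\mu|}(x_0)<\infty$.
\end{itemize}
By the third property there are $r_j\to0$ with $|\mu|(B_{4r_j}(x_0))\le4^{n+1}m_j$, where $m_j=|\mu|(B_{r_j}(x_0))$. Put $\theta_j=m_jr_j^{1-n}\to0$ and $t_j=m_jr_j^{-n}\to\infty$.

Let $p_j$ be given by (P2) on $B_{4r_j}(x_0)$. Then $p_j\to u^\star(x_0)$ uniformly on that ball. Define
\[
v_j=\theta_j^{-1}(u-p_j)(x_0+r_j\,\cdot),\qquad w_j=\theta_j^{-1}(u_{h_j}-p_j)(x_0+r_j\,\cdot).
\]
Fix $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and put $\alpha_j=\int\chi\,d|\A v_j|\in[1,4^{n+1}]$. If $h_j$ is large enough, then $w_j-v_j\to0$ in $L^1(B_4)$, the sequence $(w_j)$ is bounded in $W^{\A,1}(B_3)$ by (F1), and
\[
d_0\alpha_j+o(1)=\int\chi(y)\,t_j^{-1}f\big(x_0+r_jy,\ p_j(x_0+r_jy)+\theta_jw_j(y),\ t_j\A w_j(y)\big)\,dy.
\]
Let $\Phi\le f^\infty(x_0,u^\star(x_0),\cdot)$ be linear, with equality at $e_0$; it exists by \cite{KK}. Apply Corollary~\ref{cor:seq} on $B_2$ with $\Lambda_j=\theta_j^{-1/2}$. Outside $U_j$, the second argument of $f$ is uniformly close to $u^\star(x_0)$. On $U_j$ we use only $f\ge0$. By (F2) and \eqref{eq:rec},
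\[
d_0\alpha_j\ge\int\chi\,\Phi(\A\tilde w_j)-o(1)=\int\chi\,d\Phi(\A v_j)-o(1)=\Phi(e_0)\,\alpha_j-o(1).
\]
The first equality follows by integration by parts, since $\tilde w_j-v_j\to0$ in $L^1(B_2)$. Hence $d_0\ge f^\infty(x_0,u^\star(x_0),e_0)$.

\smallskip\emph{Step 2. Jump points.}
For $\Ha$-almost every $x_0\in J_u$, the blow-ups of $\varpi$ at $x_0$, normalized by $r^{1-n}$, converge weakly-$*$ to $d_0\Ha\mres\nu^\perp$. Here $\nu=\nu_u(x_0)$, and $d_0<\infty$ is the density of $\varpi$ with respect to $\Ha\mres J_u$. Let $Q$ be a unit cube as in the definition of $K_f$, and let $z$ equal $u^\pm(x_0)$ on $\{\pm y\cdot\nu>0\}$. A diagonal argument gives $w_j=u_{h_j}(x_0+r_j\,\cdot)\to z$ in $L^1(3Q)$ and
\[
e_j:=r_jf(x_0+r_jy,w_j,\A w_j/r_j)\overset*\rightharpoonup d_0\Ha\mres\nu^\perp\qquad\text{in }3Q.
\]
By (F1), $|\A w_j|\le Ce_j$.

Choose $\Lambda_j\to\infty$ so slowly that, by (F2) and \eqref{eq:rec},
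\[
f^\infty(x_0,w_j,\A w_j)\le e_j+o(1)(1+|\A w_j|)\qquad\text{on }Q\cap\{|w_j|\le\Lambda_j\}.
\]
Corollary~\ref{cor:seq} gives $\tilde w_j\to z$ in $L^1(Q)$ such that $f^\infty(x_0,\tilde w_j,\A\tilde w_j)\le e_j$ up to a term that tends to $0$ in $L^1(Q)$.

Let $s<1$, and let $\chi\in C_c^\infty(Q;[0,1])$ equal $1$ on $sQ$. Put $w_j'=\chi\tilde w_j+(1-\chi)\rho_{1/j}*z$. Then $\limsup_j\int_{Q\setminus sQ}|\A w'_j|\le C(1-s)$. After periodic extension and mollification, $w_j'$ is admissible for $K_f$, and the mollification changes its energy arbitrarily little. Thus
\[
K_f(x_0,u^+(x_0),u^-(x_0),\nu)\le d_0+C(1-s).
\]
Letting $s\to1$ completes the proof of the lower bound.

\subsection{The upper bound}
Smooth approximation \cite[Theorem~2.8]{BDG} gives $\Fb(u;O)\le C(|O|+|\mu|(O))$. Let $O'\Subset O$ and $O''$ be open. Join almost optimal sequences for $O$ and $O''$ by one of $J$ cut-offs with disjoint transition layers in $O\setminus O'$. By (F1), a suitable layer costs at most $C/J+o(1)$. Hence $\Fb(u;O'\cup O'')\le\Fb(u;O)+\Fb(u;O'')$. Together with the growth bound, this gives inner regularity. Superadditivity on disjoint sets is clear. By the De Giorgi--Letta criterion \cite[Theorem~1.53]{AFP}, $\Fb(u;\cdot)$ extends to a measure, which is absolutely continuous with respect to $\Le+|\mu|$. We bound its densities.

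\smallskip\emph{Step 1. Lebesgue and Cantor points.}
Let $B\Subset\Omega$ be a ball and use $u_s=\rho_s*u$ as a recovery sequence. The Lipschitz bound and dominated convergence give
\[
\Fb(u;B)\le\int_Bf(x,u,\A^au)\,dx+C|\mu^s|(\overline B),
\]
where $\mu^s$ is the singular part of $\mu$. This bounds the density with respect to $\Le$.

Next let $e_0\in\mathcal I$ be a unit vector. Convexity along $e_0$ gives $f(x,v,te_0)\le C+tf^\infty(x,v,e_0)$ for $t\ge0$. Taking $t=\rho_s*|\mu|(x)$, we get
\[
f(x,u_s,\A u_s)\le C+\int\rho_s(x-y)\big[f^\infty(x,u_s(x),e_0)+C|e(y)-e_0|\big]\,d|\mu|(y).
\]
If $y\notin S_u$, then $\sup_{B_s(y)}|u_s-u^\star(y)|\to0$. Integrating over $B$ and using Fatou's lemma for bounded functions,
\[
\Fb(u;B)\le C|B|+\int_{\overline B\setminus S_u}f^\infty(y,u^\star,e)\,d|\mu|+C|\mu|(\overline B\cap S_u)+C\int_{\overline B}|e-e_0|\,d|\mu|.
\]
Let $B$ shrink to a typical point $x_0$ for $|\A^cu|$, and take $e_0=e(x_0)$. By Proposition~\ref{prop:cont}, $S_u$ has $|\mu|$-density zero at $x_0$. So the density of $\Fb(u;\cdot)$ with respect to $|\mu|$ is at most $f^\infty(x_0,u^\star(x_0),e(x_0))$.

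\smallskip\emph{Step 2. Jump points.}
Let $\Sigma$ be a $C^1$ hypersurface and let $x_0$ be a typical point of $J_u\cap\Sigma$. Put $a=u^+(x_0)$, $b=u^-(x_0)$ and $\nu=\nu_u(x_0)$. Let $(Q,w)$ be admissible for $K_f(x_0,a,b,\nu)$. In coordinates adapted to $Q$, we have $x_0=0$, and $\Sigma$ is locally a graph $\{x_n=\gamma(x')\}$ with $\gamma(0)=0$ and $\nabla\gamma(0)=0$.

As in \cite{AS}, we first remove the jump. Let $z$ equal $a$ above $\Sigma$ and $b$ below it, and put $v=u-z$. By (P4) and the differentiation theorem for measures, at a typical point
\begin{equation}\label{eq:typical}
|\A v|(2rQ)=o(r^{n-1}),\qquad\int_{\Sigma\cap2rQ}\min\{1,|v^+|+|v^-|\}\,d\Ha=o(r^{n-1}).
\end{equation}
Let $\phi(x)=(x',x_n-\gamma(x'))$, $v_j=\rho_{1/j}*v$ and $u_j=w(j\phi)+v_j$. Then $u_j\to u$ in $L^1(rQ)$. The map $w(j\phi)$ is locally constant outside the strip $S_j=rQ\cap\{|x_n-\gamma(x')|\le1/(2j)\}$, and $|S_j|\le r^{n-1}/j$. Since $w$ is Lipschitz and $\nabla\gamma(0)=0$, the first part of \eqref{eq:typical} gives
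\[
\int_{rQ}f(x,u_j,\A u_j)\le\int_{S_j}f\big(x,\ w(j\phi)+v_j,\ j(\A w)(j\phi)\big)+o(r^{n-1}),
\]
uniformly for large $j$.

For $x\in S_j$ we have $|v_j(x)|\le C\fint_{B_{2/j}(\hat x)}|v|$, where $\hat x=(x',\gamma(x'))$. By (P4), the upper limit of this average is at most $|v^+(\hat x)|+|v^-(\hat x)|$ for almost every $x'$. So the second part of \eqref{eq:typical} gives, for each $\eps>0$,
\[
\limsup_j\,j\,\big|S_j\cap\{|v_j|>\eps\}\big|=o(r^{n-1}).
\]
On this part of $S_j$ the integrand is at most $Cj$, with $C$ depending on $w$. On the rest of $S_j$ we use (F2), \eqref{eq:rec} and the periodicity of $w$. Letting $j\to\infty$, then $r\to0$, and then $\eps\to0$, we obtain
\[
\limsup_{r\to0}\frac{\Fb(u;rQ)}{r^{n-1}}\le\int_Qf^\infty(x_0,w,\A w)\,dy.
\]
Taking the infimum over $(Q,w)$ completes the proof of Theorem~\ref{thm:relax}. \qed

\section{Examples}\label{sec:ex}

\begin{example}[Hessians]
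Let $g\ge0$ be $2$-quasiconvex with $c|z|-C\le g(z)\le C(1+|z|)$, and let $a\ge0$ be finite and lower semicontinuous. Theorem~\ref{thm:meyers} applies to $\int_\Omega a(x,u,Du)\,g(D^2u)\,dx$. The weight $a$ may vanish, so sequences of bounded energy need not be bounded in $W^{2,1}$.
\end{example}

\begin{example}[Symmetric and deviatoric gradients]
The symmetric gradient $Eu$ is complex-elliptic for $n\ge2$, and $Eu-\frac1n(\operatorname{div}u)I$ is complex-elliptic for $n\ge3$; see \cite{AS}. Theorem~\ref{thm:relax} gives the relaxation of $\int_\Omega f(x,u,Eu)\,dx$ in $BD(\Omega)$, and that of its deviatoric analogue.
\end{example}

\begin{example}[Complex-ellipticity is needed]\label{ex:sharp}
Let $\A$ be of first order and elliptic, but not complex-elliptic. Then $\mathbb A(\xi)a=0$ for some nonzero $\xi=\xi_1+i\xi_2$ and $a=a_1+ia_2$. By ellipticity, each of the pairs $\xi_1,\xi_2$ and $a_1,a_2$ is linearly independent. Let $\phi:\mathbb C\to\mathbb C$ be Lipschitz, with $\bar\partial\phi$ real. The map $u_\phi(x)=\operatorname{Re}(a\,\phi(x\cdot\xi))$ satisfies
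\[
\A u_\phi=2\,\bar\partial\phi(x\cdot\xi)\,\mathbb A(\xi_1)a_1.
\]
Start from $\phi_0(\zeta)=\bar\zeta$. In each disc $\{|\zeta-c|<r\}$ inscribed in a square of a grid of side $2r$, replace $\phi_0$ by
\[
\phi_r(\zeta)=\bar c+\frac{r^2\,\overline{(\zeta-c)}}{\max\{|\zeta-c|,r^3\}^2}.
\]
Then $\phi_r\to\phi_0$ in $L^1_{\rm loc}$ as $r\to0$. In each disc, $\bar\partial\phi_r\ge0$ has the same mass $\pi r^2$ as $\bar\partial\phi_0$. This mass is now spread over $\{|\zeta-c|<r^3\}$, where $|\phi_r-\bar c|=r^{-4}|\zeta-c|$. So all but a vanishing fraction of it lies where $|\phi_r|$ exceeds any given bound.

Take $f(u,z)=\beta(u)|z|$, where $\beta\ge\frac12$ is continuous, equals $1$ on a neighbourhood of $u_{\phi_0}(\overline\Omega)$, and equals $\frac12$ outside a compact set. Let $\Omega$ be a ball. The maps $u_{\phi_r}$ are bounded in $W^{\A,1}(\Omega)$, and their energies converge to $1-\pi/8$ times the energy of $u_{\phi_0}$. Hence \eqref{eq:lsc} fails.
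\end{example}

\end{document}
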